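\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\title[Growth of Sobolev norms under partial confinement]{On power-law growth of Sobolev norms for the defocusing cubic Schr\"odinger equation with partial harmonic confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation in dimensions two and three, with a harmonic trap in every direction but one. For a dense set of smooth data, we prove that the Sobolev norm of order $s$ exceeds $t^{cs-1/2}$ at all large times, where $c>0$ is an absolute constant. For generic smooth data the same bound holds along a sequence of times. Thus high Sobolev norms of this autonomous equation admit no subpolynomial bound, even for small data. The proof combines a control result for the transverse motion, a stability theory with polynomial constants, and a superposition of separated profiles.
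\end{abstract}

\maketitle

\section{Introduction}

We study the defocusing cubic Schr\"odinger equation with partial harmonic confinement,
\begin{equation}\label{nls}
\begin{aligned}
(i\partial_t+\partial_x^2+\Delta_y-|y|^2)u&=|u|^2u,\qquad (x,y)\in\R\times\R^d,\\
u(0)&=u_0.
\end{aligned}
\end{equation}
The potential turns $\R\times\R^d$ into a waveguide with axis $x$. We treat both energy-subcritical cases. We call the case $d=1$ the \emph{planar problem}. The case $d=2$ is the \emph{cigar-shaped problem}, a standard model for elongated Bose--Einstein condensates.

Set $H=-\Delta_y+|y|^2-d$ and $\Lambda=-\partial_x^2+H$. The Sobolev spaces adapted to \eqref{nls} are given by
\[
\|f\|_{\HH^s}=\|(1+\Lambda)^{s/2}f\|_{L^2}\simeq\|f\|_{H^s}+\||y|^sf\|_{L^2},\qquad \HH^\infty=\bigcap_{s\ge0}\HH^s,
\]
and $\HH^\infty$ carries its natural Fr\'echet topology. Mass and energy keep the $\HH^1$ norm bounded. For defocusing equations which do not scatter, J. Bourgain [5] asked whether the higher norms can be unbounded, and how fast they can grow. In particular, one would like to know whether the growth is always $O(t^\delta)$ for every $\delta>0$. We show that for \eqref{nls} it is not. We first review earlier work.

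In [9], J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao obtained an arbitrarily large finite growth for the cubic equation on $\mathbb{T}^2$. M. Guardia and V. Kaloshin [15] estimated the time this takes. X. Chen [8] recently constructed solutions on $\mathbb{T}^2$ whose $H^s$ norm tends to infinity, including, for $s>2$, solutions with $\log\|u(t)\|_{H^s}\simeq(\log t/\log\log t)^{1/2}$. Further results on $\mathbb{T}^2$ are announced in [21].

In [17], Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia found unbounded orbits on $\R\times\mathbb{T}^d$, $2\le d\le4$, for integers $s\ge30$. Their lower bound is $\exp(c(\log\log t)^{1/2})$ along a sequence of times. They also showed that small, smooth and localized solutions on $\R\times\mathbb{T}$ have no such cascade.

In [18], Z. Hani and L. Thomann proved modified scattering for small localized solutions of \eqref{nls}. They observed that growth of Sobolev norms for the limiting resonant system would imply growth for \eqref{nls}, and left the question open. With two or more free directions one has scattering results instead (see [1]).

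In [10], M. Deng, X. Su and J. Zheng proved polynomial upper bounds for the Sobolev norms in the planar problem.

Lower bounds in the presence of a harmonic potential were obtained by E. Faou and P. Rapha\"el [12] and by Chabert [7], who add a time-dependent potential, and by V. Schwinte and L. Thomann [20] for a system of lowest Landau level equations. To our knowledge, no lower bound of power type was known for \eqref{nls}.

\textbf{A word on the resonant system:} The limiting dynamics in [17, 18] run on the time scale $\log t$, so polynomial growth for them would give only polylogarithmic growth for \eqref{nls}. We use a different regime, in which two waves cross each other very slowly.

\textbf{A word on the scope:} Our data are smooth and may be arbitrarily small, but we impose no rate of decay in $x$. We obtain growth for all $s$ above an absolute constant, which we do not optimize. We make no claim about $s$ close to $1$, about Schwartz data, or about the resonant system of [18].

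\textbf{Comparison of the two problems:} The dimension enters only through the embeddings $H^1\subset L^6$, $H^2\subset L^\infty$ and through the eigenvalues of one explicit operator. These are computed separately in Lemma \ref{eig}. Everything else is common to $d=1$ and $d=2$.

Here are our main results.

\begin{theorem}\label{main1}
There is an absolute constant $c>0$ with the following property. Let $d\in\{1,2\}$. For every $u_0$ in a dense subset of $\HH^\infty$, there is $t_0$ such that the solution of \eqref{nls} satisfies
\begin{equation}\label{growth}
\|u(t)\|_{\HH^s}\ge t^{cs-\frac12}\quad\text{and}\quad\sup_{t\le t'\le t+\pi}\|u(t')\|_{H^s}\ge t^{cs-\frac12}\qquad\text{for all }s\ge0,
\end{equation}
at every time $t\ge t_0$.
\end{theorem}

\begin{theorem}\label{main2}
Let $d\in\{1,2\}$. For every $u_0$ in a dense $G_\delta$ subset of $\HH^\infty$, the solution of \eqref{nls} satisfies \eqref{growth} along a sequence of times tending to $+\infty$.
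\end{theorem}

In particular, the polynomial upper bounds of [10] cannot be replaced by subpolynomial ones. The second inequality in \eqref{growth} shows that the ordinary Sobolev norms grow as well.

The mechanism is the following. A long and dilute condensate is at rest in the waveguide. Each of its cross sections is the Gaussian ground state, displaced in phase space by a vector $z$ which varies slowly with $x$. The trap makes such a state oscillate rigidly, and the nonlinearity does not damp the oscillation. This is a form of Kohn's theorem [19]. A much weaker packet moves slowly along the axis, and so it sees $z$ as a time-dependent control. The effect of the crossing is proportional to the mass of the condensate divided by the speed of the packet. Hence a small condensate can store a very long control. We choose one which lifts part of the packet to the $N$-th level of $H$ in a time polynomial in $N$.

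The main difficulty is that the crossing lasts $A\gg1$ nonlinear times, with $A$ a power of $N$. Gronwall's inequality would cost $e^{CA}$ and give only logarithmic growth. Using the defocusing sign, we show that the linearized flow around the condensate grows only like a power of $A$.

Several tools have well-known precedents. Random forcing was used to produce growth for linear equations in [4, 11]. Letting one wave act as a potential for another is in the spirit of [12, 20]. The quadratic form in Section 5 is modeled on Bogoliubov's analysis of a uniform condensate [3]. Baire's theorem was applied to the growth of Sobolev norms in [13, 16].

\textbf{The organization of this paper:} Section 2 collects facts about the flow and the averaged nonlinearity. Section 3 solves the control problem. Section 4 builds an approximate solution, and Section 5 proves that a true solution stays close to it. Section 6 superposes infinitely many such solutions and proves Theorems \ref{main1} and \ref{main2}.

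\section{Notation and Preliminaries}

The notation $P\lesssim Q$ means $P\le CQ$, and a subscript indicates a parameter on which $C$ may depend. Inner products are linear in the first argument, and $\langle\cdot,\cdot\rangle_y$ is the one of $L^2(\R^d)$. A norm without a subscript is an $L^2$ norm or an operator norm on $L^2$. We put $\pi_Rf(x,y)=f(x-R,y)$.

The spectrum of $H$ is $\{0,2,4,\dots\}$ and its ground state is $h_0=\pi^{-d/4}e^{-|y|^2/2}$. We let $\kappa=\int h_0^4\in(0,1)$ and
\[
\Pi_N=\mathbf 1_{[2N,\infty)}(H),\qquad Q_N=\mathbf 1_{[N/2,\infty)}(-\Delta_y).
\]

\textbf{The flow.} Multiplying $u$ by $e^{idt}$, which changes no norm, we replace \eqref{nls} by
\begin{equation}\label{eq}
i\partial_tu=\Lambda u+|u|^2u.
\end{equation}
The Cauchy theory is standard (see [6, Chapter 9] and [1, 2]). Mehler's formula gives the usual Strichartz estimates on bounded intervals. Since \eqref{eq} is defocusing and energy-subcritical, it is globally well-posed in $\HH^1$, with $u\in L^2_{t,loc}L^\infty_{x,y}$. The estimate $\||u|^2u\|_{\HH^k}\lesssim_k\|u\|_{L^\infty}^2\|u\|_{\HH^k}$ then propagates $\HH^k$ for every integer $k$. We denote the flow by $\Phi_t$. As $\HH^2$ is an algebra, $u_0\mapsto\Phi_tu_0$ is continuous from $\HH^2$ to $C([0,T];\HH^2)$ for every $T$.

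\begin{lemma}[Decoupling]\label{dec}
Let $f,b\in\HH^2$ and $T<\infty$. Then
\[
\lim_{R\to\infty}\ \sup_{0\le t\le T}\|\Phi_t(f+\pi_Rb)-\Phi_tf-\pi_R\Phi_tb\|_{\HH^2}=0.
\]
\end{lemma}

\emph{Proof:} The function $\Phi_tf+\pi_R\Phi_tb$ is bounded in $C([0,T];\HH^2)$ uniformly in $R$. It solves \eqref{eq} up to cubic terms which contain both summands. The two orbits are compact in the algebra $\HH^2$, in which $C_c^\infty$ is dense. So these terms tend to zero in $C([0,T];\HH^2)$. Gronwall's inequality and a continuity argument give the claim. \qed

\textbf{The averaged nonlinearity.} The function $\psi=e^{itH}u$ solves
\begin{equation}\label{int}
(i\partial_t+\partial_x^2)\psi=\NN_t(\psi,\psi,\psi),\qquad
\NN_t(f_1,f_2,f_3)=e^{itH}\big(e^{-itH}f_1\,\overline{e^{-itH}f_2}\,e^{-itH}f_3\big).
\end{equation}
The maps $\NN_t$ are continuous on the Schwartz space $\mathcal S(\R^d)$, and they are smooth and $\pi$-periodic in $t$. Their mean $\TT=\frac1\pi\int_0^\pi\NN_t\,dt$ is the resonant nonlinearity of [14, 18].

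For $z=(\xi,\eta)\in\R^{2d}$, define the phase space translation and the coherent state
\[
D_zf(y)=e^{i\eta\cdot(y-\xi/2)}f(y-\xi),\qquad e_z=D_zh_0.
\]
Let $\Gamma$ be the compact abelian group generated by the operators $e^{itH}$ and, if $d=2$, by the rotations of $\R^2$. For $\gamma\in\Gamma$ we have $\gamma D_z\gamma^{-1}=D_{\gamma z}$, where $z\mapsto\gamma z$ is a linear isometry. Regarding $h_0^2$ as a multiplication operator, we set
\[
K=\frac1\pi\int_0^\pi e^{itH}h_0^2e^{-itH}\,dt,\qquad K_z=D_zKD_z^*.
\]
Then $0\le K\le1$, $K$ commutes with $\Gamma$, and $Kh_0=\kappa h_0$.

\begin{lemma}\label{cov}
For all $z$,
\begin{equation}\label{formulas}
\NN_t(e_z,e_z,f)=D_ze^{itH}h_0^2e^{-itH}D_z^*f,\qquad
\NN_t(e_z,f,e_z)=D_ze^{itH}h_0^2e^{itH}\overline{D_z^*f}.
\end{equation}
In particular $\TT(e_z,e_z,f)=K_zf$ and $\TT(e_z,e_z,e_z)=\kappa e_z$. Moreover, each iterated commutator of $K_z$ with the operators $y_j,\partial_{y_j}$ is bounded on $L^2$, uniformly in $z$.
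\end{lemma}

\emph{Proof:} We have $D_zf_1\overline{D_zf_2}D_zf_3=D_z(f_1\bar f_2f_3)$. Since $e^{-itH}\in\Gamma$, it follows that
\[
\NN_t(D_zf_1,D_zf_2,D_zf_3)=D_z\NN_t(f_1,f_2,f_3).
\]
This reduces \eqref{formulas} to $z=0$, where it follows from $Hh_0=0$. Conjugation by $e^{itH}$ rotates the operators $y_j,-i\partial_{y_j}$ among themselves, and conjugation by $D_z$ adds constants to them. So an iterated commutator only replaces $h_0^2$ by a bounded combination of its derivatives. \qed

\begin{lemma}\label{eig}
There is an orthonormal basis $(h_\mu)_{\mu\in\mathbb N^d}$ of $L^2(\R^d)$, starting with the ground state, such that:
\begin{enumerate}
\item $Hh_\mu=2|\mu|h_\mu$, the group $\Gamma$ acts on the $h_\mu$ by distinct characters, and $Kh_\mu=k_\mu h_\mu$;
\item the matrix of $\partial_{y_1}$ in this basis is real;
\item there is a sequence $\mu_j$, with $|\mu_j|=j$, for which
\[
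|\langle\partial_{y_1}h_{\mu_j},h_{\mu_{j+1}}\rangle_y|\ge\tfrac12,\qquad|k_{\mu_{j+1}}-k_{\mu_j}|\gtrsim(1+j)^{-3/2}.
\]
\end{enumerate}
Here $|\mu|$ is the sum of the entries of $\mu$.
\end{lemma}

\emph{Proof:} Once the characters are distinct, $K$ is diagonal and $k_\mu=\int h_0^2|h_\mu|^2$.

\textbf{For the planar problem:} Take the Hermite functions and $\mu_j=j$. Then $h_n'=\sqrt{n/2}\,h_{n-1}-\sqrt{(n+1)/2}\,h_{n+1}$. Integrating Mehler's formula
\[
\sum_n\zeta^nh_n(y)^2=(\pi(1-\zeta^2))^{-1/2}e^{-y^2(1-\zeta)/(1+\zeta)}
\]
against $h_0^2$ gives $\sum k_n\zeta^n=(2\pi(1-\zeta))^{-1/2}$. Hence
\[
k_n=(2\pi)^{-1/2}4^{-n}\binom{2n}{n}\simeq(1+n)^{-1/2},\qquad k_n-k_{n+1}=\frac{k_n}{2n+2}.
\]

\textbf{For the cigar-shaped problem:} Take the special Hermite functions. With $w=y_1+iy_2$ and $\zeta\in\R^2$, they are defined by
\[
E_\zeta:=\pi^{-1/2}e^{\zeta_1w+\zeta_2\bar w-\zeta_1\zeta_2-|w|^2/2}=\sum_{m,n}\frac{\zeta_1^m\zeta_2^n}{\sqrt{m!\,n!}}\,h_{(m,n)}.
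\]
The function $h_{(m,n)}$ has energy $2(m+n)$ and angular momentum $m-n$, which gives (1). The identity $\partial_{y_1}E_\zeta=\frac12(\zeta_1+\zeta_2-\partial_{\zeta_1}-\partial_{\zeta_2})E_\zeta$ gives (2). It also shows that the entries of $\partial_{y_1}$ between neighboring points of $\mathbb N^2$ have modulus at least $\frac12$. A Gaussian integration gives
\[
\int h_0^2E_\zeta\overline{E_{\zeta'}}\,dy=\frac1{2\pi}e^{(\zeta_1-\zeta_2')(\zeta_1'-\zeta_2)/2},\qquad\text{so}\qquad k_{(m,n)}=\frac{2^{-m-n}}{2\pi}\binom{m+n}{m}.
\]
Choose $\mu_0=(0,0)$, $\mu_{2n+1}=(n+1,n)$ and $\mu_{2n+2}=(n+2,n)$. Then $k_{\mu_j}\gtrsim(1+j)^{-1/2}$, and
\[
\frac{k_{\mu_1}}{k_{\mu_0}}=\frac12,\qquad\frac{k_{\mu_{2n+2}}}{k_{\mu_{2n+1}}}=1-\frac1{n+2},\qquad\frac{k_{\mu_{2n+3}}}{k_{\mu_{2n+2}}}=1+\frac1{2n+2}.
\]
This gives (3). \qed

\section{Control of the transverse motion}

Fix a nonzero $\varphi\in C_c^\infty((0,1))$ with $0\le\varphi\le1$ and $\varphi(1-X)=\varphi(X)$. From now on $N$ is a large integer and
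\[
A=2N^{14}.
\]

\begin{theorem}[Control]\label{control}
For $N$ large there is a smooth curve $z:\R\to\R^{2d}$, supported in $[0,A]$, with $|z|\le1$ and $|\partial_X^jz|\lesssim_j1$, such that the solution of
\begin{equation}\label{ode}
i\partial_Xv=K_{z(X)}v,\qquad v(0)=h_0,
\end{equation}
satisfies
\begin{equation}\label{lifted}
\|\Pi_Nv(X)\|\ge\frac1{3N}\qquad\text{for all }X\ge A.
\end{equation}
For $|X|\le7A$, each Schwartz seminorm of each $\partial_X^jv$ is at most $CA^C$, with $C$ depending only on $j$ and on the seminorm.
\end{theorem}

\emph{Proof:} We choose the curve at random, so that the expected populations of the levels follow a Markov chain.

\emph{One step.} For a vector $z_1$, let $S(z_1)$ be the unitary propagator of $i\partial_Xv=K_{\varphi(X)z_1}v$ from $X=0$ to $X=1$. Then $S(\gamma z_1)=\gamma S(z_1)\gamma^{-1}$ for $\gamma\in\Gamma$. Define $z_*$ by $D_{z_*}=\exp(-N^{-2}\partial_{y_1})$, and set
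\[
S=S(z_*),\qquad P_{\mu\mu'}=|\langle Sh_{\mu'},h_\mu\rangle_y|^2.
\]
By Lemma \ref{eig}, the matrix of $K_{\varphi(X)z_*}$ is real and symmetric. Transposing $S$ therefore reverses the time ordering, which has no effect because $\varphi$ is symmetric. So $P$ is a symmetric stochastic matrix, and thus a self-adjoint contraction on $\ell^2(\mathbb N^d)$.

By Lemma \ref{cov}, $K_{\varphi z_*}=K-N^{-2}\varphi\,[\partial_{y_1},K]+O(N^{-4})$ in operator norm. Duhamel's formula gives
\[
S=e^{-iK}+iN^{-2}\int_0^1\varphi(X)e^{-i(1-X)K}[\partial_{y_1},K]e^{-iXK}\,dX+O(N^{-4}).
\]
We have $|\int\varphi(X)e^{i\omega X}dX|\ge\cos(1)\int\varphi$ for $|\omega|\le1$. So Lemma \ref{eig} (3) gives, for $N$ large,
\begin{equation}\label{rates}
P_{\mu_j\mu_j}\ge\tfrac12,\qquad P_{\mu_j\mu_{j+1}}\gtrsim N^{-7}\qquad(0\le j<N).
\end{equation}

\emph{The random curve.} Let $\gamma_1,\dots,\gamma_A$ be independent and Haar distributed in $\Gamma$, and put
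\[
z(X)=\sum_{k=1}^A\varphi(X-k+1)\,\gamma_kz_*.
\]
Then $v(k)=\gamma_kS\gamma_k^{-1}v(k-1)$. Let $\varrho_k$ be the expectation of the orthogonal projection onto $v(k)$. If $\varrho_{k-1}$ is diagonal in the basis $(h_\mu)$, it commutes with $\Gamma$, and so
\[
\varrho_k=\int_\Gamma\gamma S\varrho_{k-1}S^*\gamma^{-1}\,d\gamma.
\]
The characters being distinct, this is the diagonal part of $S\varrho_{k-1}S^*$. By induction,
\[
\mathbb E\,|\langle v(A),h_\mu\rangle_y|^2=q(\mu),\qquad q:=P^A\delta_0.
\]

\emph{Spreading.} Since $P$ is symmetric and stochastic, the spectral theorem gives
\[
\frac12\sum_{\mu,\mu',\mu''}P_{\mu\mu'}P_{\mu\mu''}\big(q(\mu')-q(\mu'')\big)^2=\|q\|_{\ell^2}^2-\|Pq\|_{\ell^2}^2\le\sup_{0\le\zeta\le1}\zeta^A(1-\zeta)\le\frac1A.
\]
With \eqref{rates}, this yields $|q(\mu_j)-q(\mu_{j+1})|\lesssim N^{-7/2}$ for $j<N$. Hence
\[
q(\mu_N)\ge q(0)-CN^{-5/2}.
\]
Also $q(0)=\|P^{A/2}\delta_0\|_{\ell^2}^2\ge\|q\|_{\ell^2}^2$. Suppose that $\sum_{|\mu|<N}q(\mu)\ge\frac12$. This sum has at most $N^2$ terms, so $\|q\|^2_{\ell^2}\ge1/(4N^2)$, and then $q(\mu_N)\ge1/(8N^2)$ for $N$ large. Otherwise $\sum_{|\mu|\ge N}q(\mu)\ge\frac12$. In both cases
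\[
\mathbb E\,\|\Pi_Nv(A)\|^2\ge\frac1{8N^2}.
\]
So some choice of the $\gamma_k$ gives \eqref{lifted} at $X=A$. The bound persists for $X\ge A$, where $z=0$ and $K_z=K$ commutes with $\Pi_N$.

\emph{Regularity.} Let $G$ be a product of $k$ of the operators $y_j,\partial_{y_j}$. By Lemma \ref{cov}, $[G,K_z]$ is a sum of bounded operators composed with shorter products. Since $K_z$ is self-adjoint, induction on $k$ gives $\|Gv(X)\|\lesssim_k(1+|X|)^k$. The $X$-derivatives of $K_{z(X)}$ are bounded combinations of iterated commutators, so the derivatives of $v$ are estimated from \eqref{ode}. \qed

\section{The approximate solution}

Let $M\ge10$ be an absolute constant, to be fixed in Section 5. We introduce a length $\ell$, a frequency $\nu$, an amplitude $\epsilon$ and a time $T=T_N$:
\begin{equation}\label{param}
\ell=A^M,\qquad\nu=A^{-2},\qquad\epsilon^2=\frac\nu\ell,\qquad T=\frac{A}{\epsilon^2}=A^3\ell.
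\end{equation}
We work on $0\le t\le3T$ and use the variables
\[
X=x/\ell,\qquad\tau=2\epsilon^2t\in[0,6A],\qquad\Theta=\nu x-\nu^2t.
\]
We write $P\lessapprox Q$ if $P\le CA^CQ$ with $C$ \emph{independent of $M$ and $N$}. Only finitely many such inequalities will be used. Thus any fixed negative power of $\ell$ absorbs all their constants, once $M$ and then $N$ are large.

We call $F(t,\tau,X,y)$ a \emph{regular profile} if it is smooth, $\pi$-periodic in $t$, supported in $|X|\le7A$, and if each Schwartz seminorm in $y$ of each derivative in $(t,\tau,X)$ is $\lessapprox1$. Regular profiles are preserved by $e^{-itH}$, $\NN_t$ and $\TT$. Viewed as functions of $(t,x,y)$, they satisfy $\|e^{ij\Theta}F\|_{\HH^1}\lessapprox\ell^{1/2}$ for $|j|\le3$.

Let $0\le\chi\le1$ be equal to $1$ on $[-1,6A]$ and supported in $[-2,7A]$, with $|\chi^{(j)}|\lesssim_j1$. With $z$ and $v$ from Theorem \ref{control}, define the regular profiles
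\[
w=\chi(X)e^{-i\kappa\chi(X)^2\tau/2}e_{z(X)},\qquad p=\varphi(X-\tau+1)\,v(X).
\]
Note that $\chi=1$ on the support of $p$. By Lemma \ref{cov} and \eqref{ode},
\begin{equation}\label{slow}
2i\partial_\tau w=\TT(w,w,w),\qquad i(\partial_\tau+\partial_X)p=\TT(w,w,p).
\end{equation}
The condensate and the packet are
\[
W=\epsilon w,\qquad V=\ell^{-1}e^{i\Theta}p.
\]

\begin{lemma}[Approximate solution]\label{approx}
There is a smooth function $U:[0,3T]\to\HH^\infty$ such that the residual $\mathcal R=i\partial_tU-\Lambda U-|U|^2U$ and $U$ itself satisfy, uniformly in $t$,
\begin{gather}
\|\mathcal R\|_{\HH^1}\lessapprox\ell^{-2},\qquad\|U-e^{-itH}(W+V)\|_{\HH^1}\lessapprox\ell^{-1},\label{ap1}\\
\|U\|_{L^\infty}+\|\partial_tU\|_{L^\infty}\lessapprox\ell^{-1/2},\qquad\|U-e^{-itH}W\|_{L^\infty}\lessapprox\ell^{-1}.\label{ap2}
\end{gather}
\end{lemma}

\emph{Proof:} Regarding $(\tau,X)$ as parameters, we solve for $\pi$-periodic functions of $t$:
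\begin{align*}
i\partial_tw_1&=(\NN_t-\TT)(w,w,w),\\
i\partial_tp_+&=2(\NN_t-\TT)(w,w,p),\\
(i\partial_t-2\nu^2)p_-&=\NN_t(w,p,w).
\end{align*}
The first two right sides have mean zero, so we integrate them from $t=0$. The third equation, with right side $F$, has the periodic solution
\[
p_-(t)=-i\,(1-e^{-2\pi i\nu^2})^{-1}\int_0^\pi e^{-2i\nu^2t'}F(t-t')\,dt',
\]
whose prefactor is $O(A^4)$. So $w_1$ and $p_\pm$ are regular profiles. Put $U=e^{-itH}\Psi$, where
\[
\Psi=W+V+\epsilon^3w_1+\epsilon^2\ell^{-1}\big(e^{i\Theta}p_++e^{-i\Theta}p_-\big).
\]
Up to powers of $A$, the four terms have amplitudes $\ell^{-1/2}$, $\ell^{-1}$, $\ell^{-3/2}$ and $\ell^{-2}$. This gives \eqref{ap2} and the second bound in \eqref{ap1}.

Let $\equiv$ denote equality modulo finitely many terms $\ell^{-5/2}e^{ij\Theta}F$, with $|j|\le3$ and $F$ a regular profile. Since $\nu/\ell=\epsilon^2$,
\begin{align*}
(i\partial_t+\partial_x^2)\Psi\equiv{}&\epsilon^3\big(2i\partial_\tau w+i\partial_tw_1\big)+\epsilon^2\ell^{-1}e^{i\Theta}\big(2i(\partial_\tau+\partial_X)p+i\partial_tp_+\big)\\
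&+\epsilon^2\ell^{-1}e^{-i\Theta}(i\partial_t-2\nu^2)p_-,
\end{align*}
where on the right $\partial_t$ acts on the periodic variable only. Expanding the nonlinearity,
\[
\NN_t(\Psi,\Psi,\Psi)\equiv\epsilon^3\NN_t(w,w,w)+\epsilon^2\ell^{-1}\big(2e^{i\Theta}\NN_t(w,w,p)+e^{-i\Theta}\NN_t(w,p,w)\big).
\]
The two expressions agree by \eqref{slow} and the choice of $w_1,p_\pm$. By \eqref{int}, $e^{itH}\mathcal R\equiv0$, which proves the first bound in \eqref{ap1}. \qed

\section{Stability theory}

The linearized equation around $W$ has coefficients of size $\epsilon^2$, and $\epsilon^2T=A$. The next result avoids the resulting exponential loss.

\begin{theorem}[Linear stability]\label{lin}
Let $M$, and then $N$, be large. Let $T'\le3T$, and suppose that $r\in C^1([0,T'];\HH^2)$ solves
\begin{equation}\label{lineq}
(i\partial_t+\partial_x^2)r=2\NN_t(W,W,r)+\NN_t(W,r,W)+F.
\end{equation}
Then
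\[
\sup_{0\le t\le T'}\|r(t)\|\lessapprox\|r(0)\|+\int_0^{T'}\|F(t)\|\,dt.
\]
\end{theorem}

\emph{Proof:} We correct $\|r\|^2$ by two quadratic forms. In this proof $\chi$ and $z$ are evaluated at $x/\ell$. Set
\[
a=\kappa^{1/2}\epsilon\chi,\qquad g=a^2,\qquad\mathbf e=e^{-igt}e_z,\qquad\alpha(t,x)=\langle r,\mathbf e\rangle_y.
\]
Then $W=\epsilon\chi\mathbf e$, $0\le g\le\epsilon^2\le\ell^{-1}$ and $\|\alpha\|\le\|r\|$. By \eqref{formulas},
\begin{equation}\label{free}
\|\partial_tr-i\partial_x^2r\|\le3\epsilon^2\|r\|+\|F\|.
\end{equation}

\emph{Step 1: the oscillating part.} For $0\le\sigma\le\infty$, define the symmetric bilinear form
\[
\mathfrak c_{t,\sigma}(f_1,f_2)=\iint\epsilon^2\chi^2e^{2igt}\,h_0^2\,\big(e^{-(\sigma+it)H}D_z^*f_1\big)\big(e^{-(\sigma+it)H}D_z^*f_2\big)\,dy\,dx,
\]
where for $\sigma=\infty$ the exponential means the projection onto $h_0$. The operator $r\mapsto\NN_t(W,W,r)$ is self-adjoint. So \eqref{formulas} gives
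\[
\frac d{dt}\|r\|^2=-2\Im\mathfrak c_{t,0}(r,r)+2\Im\langle F,r\rangle,\qquad\mathfrak c_{t,\infty}(r,r)=\int g\alpha^2\,dx.
\]
By the spectral gap of $H$, the form $\mathfrak d_{t,\sigma}=\mathfrak c_{t,\sigma}-\mathfrak c_{t,\infty}$ has norm at most $2\epsilon^2e^{-2\sigma}$ on $L^2$. It satisfies
\[
\partial_t\mathfrak d_{t,\sigma}(f_1,f_2)=i\partial_\sigma\mathfrak d_{t,\sigma}(f_1,f_2)+\mathfrak d_{t,\sigma}(2igf_1,f_2).
\]
Put $r_\sigma=e^{\sigma\partial_x^2}r$ and
\[
\mathcal I=\int_0^\infty\mathfrak d_{t,\sigma}(r_\sigma,r_\sigma)\,d\sigma,\qquad\text{so that}\qquad|\mathcal I|\le\epsilon^2\|r\|^2.
\]
The norm of $\partial_tr_\sigma-i\partial_\sigma r_\sigma$ is bounded by the right side of \eqref{free}. Up to errors, the $t$-derivative of the integrand is therefore $i$ times its $\sigma$-derivative, and
\[
\frac{d\mathcal I}{dt}=-i\,\mathfrak d_{t,0}(r,r)+O\big(\epsilon^4\|r\|^2+\epsilon^2\|r\|\|F\|\big).
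\]
Let us write $\mathrm{Err}$ for any quantity with $|\mathrm{Err}|\lessapprox\ell^{-3/2}\|r\|^2+\|r\|\|F\|$. We have shown that
\begin{equation}\label{step1}
\frac d{dt}\big(\|r\|^2+2\Re\mathcal I\big)=-2\Im\int g\alpha^2\,dx+\mathrm{Err}.
\end{equation}

\emph{Step 2: the component along the condensate.} The function $h_0^3-\kappa h_0$ is orthogonal to $h_0$, so we may define
\[
\mathbf n=\epsilon^2\chi^2e^{-igt}D_ze^{itH}(h_0^3-\kappa h_0),\qquad
\mathbf f=\epsilon^2\chi^2e^{-igt}D_ze^{itH}(iH)^{-1}(h_0^3-\kappa h_0).
\]
Let $\omega=\langle r,\mathbf n\rangle_y$ and $\rho=\langle r,\mathbf f\rangle_y$. By \eqref{formulas},
\[
\langle\NN_t(W,W,r),\mathbf e\rangle_y=g\alpha+\omega,\qquad\langle\NN_t(W,r,W),\mathbf e\rangle_y=g\bar\alpha+\bar\omega.
\]
We pair \eqref{lineq} with $\mathbf e$ and use $\partial_t\mathbf e=-ig\mathbf e$. With $\mathcal L=-\partial_x^2+g$, we find
\[
i\partial_t\alpha=\mathcal L\alpha+g\bar\alpha+2\omega+\bar\omega+2\partial_x\langle r,\partial_x\mathbf e\rangle_y-\langle r,\partial_x^2\mathbf e\rangle_y+\langle F,\mathbf e\rangle_y.
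\]
Next, $\partial_t\mathbf f=\mathbf n-ig\mathbf f$, so \eqref{free} gives
\[
\partial_t\rho=\omega+i\partial_x^2\rho-2i\partial_x\langle r,\partial_x\mathbf f\rangle_y+i\langle r,\partial_x^2\mathbf f\rangle_y+O_{L^2}\big(\epsilon^4\|r\|+\epsilon^2\|F\|\big).
\]
For $j\le2$ we have $\|\partial_x^j\mathbf e\|_{L^\infty_xL^2_y}\lessapprox\ell^{-j}$ and $\|\partial_x^j\mathbf f\|_{L^\infty_xL^2_y}\lessapprox\ell^{-1-j}$. We remove $\omega$ by setting $\beta=\alpha+i(2\rho+\bar\rho)$. Then $\|\beta-\alpha\|\lesssim\epsilon^2\|r\|$ and
\begin{equation}\label{beta}
i\partial_t\beta=\mathcal L\beta+g\bar\beta+F_0+\partial_xF_1+\partial_x^2F_2,
\end{equation}
where
\[
\|F_0\|\lessapprox\ell^{-2}\|r\|+\|F\|,\qquad\|F_1\|+\|F_2\|\lessapprox\ell^{-1}\|r\|.
\]

\emph{Step 3: the resonant part.} Define the real symmetric operators
\[
G=(\mathcal L+\lambda)^{-1},\qquad B=aGa,\qquad\text{where }\lambda=\epsilon^2A^{-2}.
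\]
Since $\mathcal L+\lambda\ge(1+A^{-2})a^2$, we have
\begin{equation}\label{B}
0\le B\le(1+A^{-2})^{-1}\le1-\tfrac12A^{-2}.
\end{equation}
This is where the defocusing sign matters. For $j=0,1,2$,
\[
\|\partial_x^jG\|\lessapprox\ell^{1-j/2},\qquad\|\partial_x^ja\|_{L^\infty}\lesssim\ell^{-1/2-j},\qquad\|\partial_x^jg\|_{L^\infty}\lesssim\ell^{-1-j}.
\]
Here the first bound follows from $\|G\|\le\lambda^{-1}$, $\|\partial_xG\|\le\lambda^{-1/2}$ and $\partial_x^2G=(g+\lambda)G-1$. Consequently $\|\partial_x^jB\|\lessapprox\ell^{-j/2}$, and the two operators
\[
\mathcal LB-g+\lambda B=-(a''+2a'\partial_x)Ga,\qquad[g,B]=-aG(g''+2g'\partial_x)Ga
\]
have norm $\lessapprox\ell^{-3/2}$. We use \eqref{beta}, moving the derivatives from $F_1,F_2$ onto $B\beta$:
\begin{equation}\label{step3}
\begin{aligned}
\frac d{dt}\Re\int\beta\,B\beta\,dx&=2\Im\int\beta\,\mathcal LB\beta\,dx+2\Im\int\bar\beta\,gB\beta\,dx+\mathrm{Err}\\
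&=2\Im\int g\alpha^2\,dx-2\lambda\Im\int\beta\,B\beta\,dx+\mathrm{Err}.
\end{aligned}
\end{equation}
In the last line we used $2|\Im\int\bar\beta\,gB\beta|\le\|[g,B]\|\|\beta\|^2$, and we replaced $\beta$ by $\alpha$ in the first term.

\emph{Step 4: conclusion.} Let
\[
\mathcal E=\|r\|^2+2\Re\mathcal I+\Re\int\beta\,B\beta\,dx,
\]
and write $\beta=\beta_1+i\beta_2$ with $\beta_1,\beta_2$ real. By \eqref{B},
\[
\Re\int\beta\,B\beta\,dx=\langle B\beta_1,\beta_1\rangle-\langle B\beta_2,\beta_2\rangle\ge-\big(1-\tfrac12A^{-2}\big)\big(\|\beta\|^2-\|\beta_1\|^2\big).
\]
Since $\|\beta\|^2\le(1+C\epsilon^2)\|r\|^2$ and $\epsilon^2\ll A^{-2}$, we obtain, with absolute constants,
\[
A^{-2}\|r\|^2+\|\beta_1\|^2\lesssim\mathcal E\lesssim\|r\|^2.
\]
In particular $|\Im\int\beta\,B\beta|\le2\|\beta_1\|\|\beta_2\|\lesssim A\mathcal E$. The terms $\Im\int g\alpha^2$ cancel when we add \eqref{step1} and \eqref{step3}, and we get
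\[
\Big|\frac{d\mathcal E}{dt}\Big|\le C\lambda A\,\mathcal E+CA^C\big(\ell^{-3/2}\mathcal E+\mathcal E^{1/2}\|F\|\big).
\]
By \eqref{param}, $\lambda AT=1$, and $A^C\ell^{-3/2}T\le1$ for $M$ large. Gronwall's inequality for $\mathcal E^{1/2}$ finishes the proof. \qed

\begin{theorem}[Nonlinear stability]\label{nonlin}
Let $M$, and then $N$, be large, and let $b_N=(W+V)|_{t=0}$. Then $\|b_N\|_{\HH^s}\lesssim_sN^{-7}$ for every $s$, and
\begin{equation}\label{close}
\sup_{0\le t\le3T}\|\Phi_tb_N-e^{-itH}(W+V)\|\lessapprox\ell^{-1}.
\end{equation}
\end{theorem}

\emph{Proof:} Since $z=0$ for $X\le0$,
\[
b_N=\epsilon\chi(X)e_{z(X)}+\ell^{-1}e^{i\nu x}\varphi(X+1)e^{-i\kappa X}h_0.
\]
Hence $\|b_N\|_{\HH^s}^2\lesssim_s\epsilon^2\ell A+\ell^{-1}\lesssim A^{-1}$, which is the first claim.

Write $f(u)=|u|^2u$, and let $f'(U)q=2|U|^2q+U^2\bar q$ be its differential. The error $q=\Phi_tb_N-U$ solves
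\[
i\partial_tq=\Lambda q+f(U+q)-f(U)-\mathcal R,\qquad\|q(0)\|_{\HH^1}\lessapprox\ell^{-1}.
\]
Let $[0,T']\subset[0,3T]$ be the largest interval on which
\begin{equation}\label{boot}
\|q(t)\|_{\HH^1}\le\ell^{-7/8}.
\end{equation}
The function $r=e^{itH}q$ solves \eqref{lineq} with
\[
e^{-itH}F=f(U+q)-f(U)-f'(e^{-itH}W)q-\mathcal R.
\]
By Lemma \ref{approx}, \eqref{boot} and the Sobolev embedding,
\[
\|F\|\lessapprox\ell^{-3/2}\|q\|+\ell^{-1/2}\|q\|_{L^4}^2+\|q\|_{L^6}^3+\ell^{-2}\lessapprox\ell^{-2}.
\]
As $T\lessapprox\ell$, Theorem \ref{lin} gives
\begin{equation}\label{L2}
\|q(t)\|\lessapprox\ell^{-1}\qquad\text{on }[0,T'].
\end{equation}

To improve \eqref{boot} we use the relative energy
\[
\mathcal J=\frac12\langle\Lambda q,q\rangle+\iint\Big(\frac14|U+q|^4-\frac14|U|^4-\Re\big(\overline{f(U)}q\big)\Big)\,dx\,dy.
\]
The integrand is nonnegative by convexity, and $\mathcal J(0)\lessapprox\ell^{-2}$. The equation for $q$, and the symmetry of $f'(U)$ for the real inner product, give
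\[
\frac{d\mathcal J}{dt}=\Re\langle\Lambda q+f(U+q)-f(U),i\mathcal R\rangle+\Re\langle f(U+q)-f(U)-f'(U)q,\partial_tU\rangle.
\]
By Lemma \ref{approx}, \eqref{boot} and \eqref{L2},
\[
\Big|\frac{d\mathcal J}{dt}\Big|\lessapprox\ell^{-2}\|q\|_{\HH^1}+\ell^{-1}\|q\|^2+\ell^{-1/2}\|q\|_{L^3}^3\lessapprox\ell^{-23/8}.
\]
Thus $\mathcal J\lessapprox\ell^{-15/8}$, and $\|q\|_{\HH^1}\lessapprox\ell^{-15/16}$ on $[0,T']$. For $M$ and $N$ large this improves \eqref{boot} strictly, so $T'=3T$. Now \eqref{close} follows from \eqref{L2} and \eqref{ap1}. \qed

We now fix $M$, so large that the preceding results hold and that the left side of \eqref{close} is at most $\ell^{-3/4}$ for large $N$.

\section{Superposition of the profiles}

We measure the transfer to high levels by
\[
\MM_N(u_0,t)=\min\Big\{\|\Pi_N\Phi_tu_0\|^2,\ \frac1\pi\int_t^{t+\pi}\|Q_N\Phi_{t'}u_0\|^2\,dt'\Big\}.
\]
This is a continuous function on $\HH^2\times[0,\infty)$. Recall that $T_N=(2N^{14})^{M+3}$.

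\begin{lemma}[One profile]\label{one}
For $N$ large, $\MM_N(b_N,t)\ge2/T_N$ for all $t\in[T_N,2T_N]$.
\end{lemma}

\emph{Proof:} For such $t$ we have $\tau\ge2A$, so $p$ is supported in $X\ge A$. By \eqref{lifted},
\[
\|\Pi_NV(t)\|\gtrsim N^{-1}\ell^{-1/2}.
\]

To pass to $Q_N$, let $Hh=2nh$ with $n\ge N$ and $\|h\|=1$. The Fourier transform acts as a scalar on each eigenspace of $H$, so $\|\nabla h\|^2=\|yh\|^2\ge n$. Also $\|\Delta h\|\lesssim n$. The inequality $\|\nabla h\|^2\le N/2+\|Q_Nh\|\|\Delta h\|$ then gives $\|Q_Nh\|\gtrsim1$. Different eigenspaces are orthogonal in time over one period, so
\[
\frac1\pi\int_t^{t+\pi}\|Q_Ne^{-it'H}V(t)\|^2\,dt'\gtrsim\|\Pi_NV(t)\|^2.
\]
The factor $e^{i\Theta}$ commutes with $Q_N$ and $H$, and $e^{-i\Theta}V$ changes by $O(\ell^{-3/2})$ in $L^2$ during one period. So we may replace $V(t)$ by $V(t')$ in the integral.

The states $e^{-itH}e_z$, $|z|\le1$, form a bounded set in $\mathcal S(\R^d)$. Hence
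\[
\|\Pi_Ne^{-itH}W\|+\|Q_Ne^{-itH}W\|\lesssim_kN^{-k}
\]
for every $k$. This is negligible, because $\ell$ is a fixed multiple of a power of $N$. The error $\ell^{-3/4}$ from \eqref{close} is negligible as well. We conclude that $\MM_N(b_N,t)\gtrsim N^{-2}\ell^{-1}=A^3N^{-2}/T_N$. \qed

\begin{lemma}[Two profiles]\label{two}
Let $f,b\in\HH^2$, $n\ge1$, $T<\infty$ and $\delta>0$. For all large $R$,
\[
\MM_n(f+\pi_Rb,t)\ge\MM_n(f,t)+\MM_n(b,t)-\delta\qquad(0\le t\le T).
\]
\end{lemma}

\emph{Proof:} Let $P$ be $\Pi_n$ or $Q_n$. It commutes with $\pi_R$. By compactness of the orbits, $\langle P\Phi_tf,\pi_RP\Phi_tb\rangle\to0$ as $R\to\infty$, uniformly on $[0,T+\pi]$. With Lemma \ref{dec}, this gives
\[
\|P\Phi_t(f+\pi_Rb)\|^2\longrightarrow\|P\Phi_tf\|^2+\|P\Phi_tb\|^2
\]
uniformly on the same interval, and the claim follows. \qed

\textbf{Proof of Theorem \ref{main1}:} Put $c=1/(30(M+3))$. For $N$ large and $t\in[T_N,2T_N]$ we have $t^{2c}\le N/2$. By the definitions of $\Pi_N$ and $Q_N$,
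\begin{equation}\label{implies}
\MM_N(u_0,t)\ge1/T_N\quad\text{implies \eqref{growth} at time }t.
\end{equation}

Let $f\in\HH^\infty$. Take $N_0$ so large that Lemma \ref{one} and \eqref{implies} hold, and $T_{N+1}\le2T_N$, for all $N\ge N_0$. Starting from $f_{N_0-1}=f$, we construct $f_N=f_{N-1}+\pi_{R_N}b_N$ such that
\begin{equation}\label{ind}
\min_{T_n\le t\le2T_n}\MM_n(f_N,t)>1/T_n\qquad\text{for }N_0\le n\le N.
\end{equation}
At step $N$ these are finitely many strict inequalities. Those with $n<N$ hold for $f_{N-1}$ by induction, and the one with $n=N$ holds for $b_N$ by Lemma \ref{one}. By Lemma \ref{two}, all of them hold for $f_N$ if $R_N$ is large enough.

Translations preserve the $\HH^s$ norms. So by Theorem \ref{nonlin}, $f_N$ converges in $\HH^\infty$ to some $u_0$, with
\[
\|u_0-f\|_{\HH^s}\lesssim_sN_0^{-6}\qquad\text{for every }s.
\]
Letting $N\to\infty$ in \eqref{ind}, we get $\MM_n(u_0,t)\ge1/T_n$ for all $n\ge N_0$ and $t\in[T_n,2T_n]$. These intervals cover $[T_{N_0},\infty)$, so \eqref{growth} holds for every $t\ge T_{N_0}$. Since $f$ is arbitrary and $N_0$ is arbitrarily large, such data are dense. \qed

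\textbf{Proof of Theorem \ref{main2}:} The sets
\[
\mathcal O_n=\bigcup_{N\ge n}\big\{u_0\in\HH^\infty:\ \MM_N(u_0,T_N)>1/T_N\big\}
\]
are open. Given $f\in\HH^\infty$ and a large $N\ge n$, Lemmas \ref{one} and \ref{two} show that $f+\pi_Rb_N\in\mathcal O_n$ for some $R$. Since $b_N\to0$ in $\HH^\infty$, each $\mathcal O_n$ is dense. By Baire's theorem, $\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set. By \eqref{implies}, each of its elements satisfies \eqref{growth} at $t=T_N$ for infinitely many $N$. \qed

\end{document}
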